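\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\affQ}{\mathrm{Aff}(\QQ)}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Absolute continuity for rational affinities]{Absolute continuity of the real boundary for random walks on rational affinities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely supported random walk on $\affQ$ that contracts the real line in mean converges to a random real number. We show that the law of this number is absolutely continuous as soon as the entropy of the walk exceeds the rate of contraction. The maps may have different slopes, and some of them may expand. This proves the conjectured sharp criterion for absolute continuity of self-similar measures on the line in the case of rational coefficients. The regularity of the real factor of the Poisson boundary is deduced from the presence of a $p$-adic factor.
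\end{abstract}

\maketitle

\section*{Introduction}

Let $\mu$ be a finitely supported probability measure on
\[
\affQ=\{(a,b):x\mapsto ax+b \mid a\in\QQ^*,\ b\in\QQ\},
\]
and let $g_1,g_2,\dots$ be independent with law $\mu$. Each prime $p$, and also $p=\infty$, gives a drift $\phi_p=\int\log|a|_p\,d\mu(a,b)$. When $\phi_p<0$, the points $g_1\cdots g_n\cdot0$ converge in $\QQ_p$, where $\QQ_\infty=\RR$. Brofferio \cite{Br} proved that these limits, taken together, form the Poisson boundary.

That theorem identifies the boundary as a space, but does not describe the measure on it. Suppose that $\chi=-\phi_\infty$ is positive, and let $\nu$ be the law of the real limit. One would like to know when $\nu$ has a density $f$, that is, when the harmonic functions coming from the real line are given by a Poisson kernel in the classical sense,
\[
(a,b)\mapsto\int_\RR\psi(x)\,\frac1{|a|}f\Big(\frac{x-b}a\Big)\,dx .
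\]
There is one general obstruction. Let $h=\lim H(g_1\cdots g_n)/n$ be the entropy of the walk. The dimension of $\nu$ is at most $h/\chi$, so $\nu$ is singular if $h<\chi$. A folklore conjecture, stated by Kittle and Kogler \cite{KK1} for similarities of $\RR^d$, predicts absolute continuity whenever $h>\chi$. We prove it for rational affinities.

\begin{thm}\label{main}
Let $\mu$ be a finitely supported probability measure on $\affQ$ with $\chi>0$. If $h>\chi$, then $\nu$ is absolutely continuous with respect to Lebesgue measure.
\end{thm}

The slopes are arbitrary and exact overlaps are allowed. If the support of $\mu$ freely generates a semigroup, then $h=H(\mu)$ and the hypothesis can be checked at once. For instance, $\nu$ has a density when $\mu$ is uniform on one of the pairs
\[
\{\tfrac23x,\ \tfrac25x+1\},\qquad\{\tfrac43x,\ \tfrac27x+1\},\qquad
\{\tfrac n{n+1}x,\ \tfrac n{n+2}x+1\}\quad(n\ge3).
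\]
Each pair is free, because for a suitable prime $p$ it maps $\ZZ_p$ into two disjoint balls. The last family was treated in \cite{KK1} for $n$ sufficiently large. Taking weights proportional to the $|a_i|$ in Theorem \ref{main} gives a statement about sets.

\begin{cor}
If finitely many contractions $(a_i,b_i)\in\affQ$ freely generate a semigroup and $\sum|a_i|>1$, then their attractor has positive Lebesgue measure.
\end{cor}

The dimension of self-similar measures is now well understood. For contractions it equals $\min(1,h/\chi)$, by Hochman's work \cite{Ho} for algebraic coefficients and by the recent preprints \cite{KK2,OA} in general. Absolute continuity is known for typical parameters in families \cite{So,Sh,SSS}, which says nothing about a given rational system. The known explicit examples either have a very special algebraic slope, as in \cite{Ga}, or need $h/\chi$ to be large in terms of the height of the coefficients \cite{Va,KK1,KK3}.

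We write $\nu$ as a mixture of infinite convolutions, following \cite{SSS}. As in \cite{Sh}, each of them is split into a factor of full dimension and a factor that damps Fourier coefficients. The argument of \cite{Sh} needs power Fourier decay, which is not known here. We replace it with a count of the frequencies that are poorly damped. The inequality $h>\chi$ forces $\phi_p<0$ for some prime $p$, and these frequencies turn out to be integers that are sums of a small number $N$ of terms of large $p$-adic norm. We show that there are only $e^{o(N)}$ of them, apart from the choices made in long dense clusters of terms. The factor of full dimension compensates for those choices. The proof uses the subspace theorem and is not effective. We do not treat the critical case $h=\chi$, nor irrational coefficients.

Section 1 contains the notation and the splitting of the walk. In Section 2 we study the factor of full dimension. In Section 3 we encode frequencies by expansions and estimate the damping. The main $p$-adic entropy estimate is proved in Section 4, and Theorem \ref{main} in Section 5.

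\section{Preliminaries}

\subsection{Notation and quoted results}

From now on $h>\chi>0$. The letters $c,C$ denote positive constants that depend only on $\mu$ and may change from line to line. Any other dependence is shown by a subscript. For a finite set $P$ of primes, $\ZZ(P)$ is the ring $\ZZ[1/l:l\in P]$ and $(P)$ is its group of units. We write $v_l$ for the $l$-adic valuation, and $x\equiv y \bmod p^t$ for $v_p(x-y)\ge t$, where $t\in\ZZ$. The distance from $x$ to $\ZZ$ is $\|x\|$, and $\hat\rho(\xi)=\int e^{2\pi i\xi x}d\rho(x)$. Time intervals are intervals of $\ZZ$.

Shannon entropy is $H$ and mutual information is $\MI$. We shall use Gibbs' inequality
\begin{equation}\label{gibbs}
H(X)+\EE\log f(X)\le\log\sum_xf(x)\qquad(f\ge0),
\end{equation}
which is an equality when the law of $X$ is proportional to $f$. For real $X$, put $H(X;r)=H(\lfloor X/r\rfloor)$. This changes by $O(1)$ when $X$ is translated or reflected, or when $r$ is doubled. If $Y$ is independent of $X$ and $r'<r$, conditioning on $Y$ gives
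\begin{equation}\label{conc}
H(X+Y;r')-H(X+Y;r)\ge H(X;r')-H(X;r)-C .
\end{equation}

We quote two theorems. The first is Hochman's inverse theorem \cite[Theorem 2.7]{Ho}, with its conclusion inserted in the multiscale formula for entropy \cite[Lemma 3.4]{Ho}.

\begin{thmA}
For every $\varepsilon>0$ and integer $L\ge1$ there is $\eta>0$ such that the following holds for large $n$. If $U,V$ are independent with values in $[0,1]$ and $H(U+V;2^{-n})\le H(V;2^{-n})+\eta n$, then
\[
H(U;2^{-n})\le\varepsilon n+\#\{1\le i\le n: H(V;2^{-i-L})-H(V;2^{-i})\ge(1-\varepsilon)L\log2\}.
\]
\end{thmA}

The second is the subspace theorem of Schmidt and Schlickewei \cite[Chapter 7]{BG}.

\begin{thmB}
For each $v\in P\cup\{\infty\}$ let $L_{v,0},\dots,L_{v,j}$ be independent linear forms on $\QQ^{j+1}$, and let $\varepsilon>0$. The nonzero $x\in\ZZ(P)^{j+1}$ with
$\prod_v\prod_i|L_{v,i}(x)|_v\le\big(\prod_v\max_i|x_i|_v\big)^{-\varepsilon}$
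lie in finitely many proper subspaces of $\QQ^{j+1}$.
\end{thmB}

\subsection{Splitting the walk}

\begin{lem}\label{ladder}
After a rational change of scale on $\RR$, there are a finite set $P$ of primes, a prime $p\in P$, i.i.d.\ pairs $(a_i,b_i)\in(P)\times\ZZ(P)$ and fair bits $\zeta_i\in\{0,1\}$, independent of each other and of the pairs, with the following properties. Put $A_i=a_1\cdots a_i$, $X_m=\sum_{i\le m}A_{i-1}b_i$ and $\ell_i=v_p(a_i)$.
\begin{enumerate}
\item[(i)] $\nu$ is the law of $X_\infty+\sum_{i\ge1}A_i\zeta_i$.
\item[(ii)] $\ell_i\ge1$, and $\ell_i$ has an exponential moment.
\item[(iii)] $|a_i|\le e^{-c\ell_i}$ and $|b_i|\le e^{C\ell_i}$. For $l\in P$, $|v_l(a_i)|\le C\ell_i$ and $v_l(b_i)\ge-C\ell_i$.
\item[(iv)] $\liminf H(X_m\mid a_1,\dots,a_m)/m>\chi'$, where $\chi'=-\EE\log|a_1|$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $h>0$, two elements of the support do not commute. Their two products have the same slope. After replacing $\mu$ by $\mu*\mu$ and conjugating by a dilation, we may therefore assume that the support contains some $g$ together with $g\cdot(1,1)$. Choose $P$ so that the support lies in $(P)\times\ZZ(P)$. The product formula gives $\chi=\sum_{l\in P}\phi_l$.

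Suppose that $\phi_l\ge0$ for all $l\in P$, and let $\varepsilon>0$. With probability tending to $1$, the translation part of $g_1\cdots g_n$ has $l$-adic norm at most $e^{n(\phi_l+\varepsilon)}$ for each $l\in P$, and modulus at most $e^{\varepsilon n}$. This leaves at most $3e^{n(\chi+C\varepsilon)}$ values. The slope takes polynomially many values, so $h\le\chi$, a contradiction. Thus $\phi_p<0$ for some $p\in P$.

Fix a small $\kappa>0$. We sample each $g_k$ by first marking the index $k$ with probability $\kappa$. At a marked index, $g_k=g\cdot(1,\zeta)$ for a fair bit $\zeta$. At the other indices we use the remaining part of $\mu$. Let $\alpha_k$ be the slope of $g_1\cdots g_k$, and fix $\gamma>0$ smaller than both $\chi$ and $\EE v_p(\alpha_1)$. Let $\tau$ be the first marked $k$ such that $v_p(\alpha_k)\ge\gamma k$ and $|\alpha_k|\le e^{-\gamma k}$. By the large deviation inequality, $\tau$ has an exponential moment. Write $g_1\cdots g_\tau=(a_1,b_1)(1,\zeta_1)$, where $\zeta_1$ is the last bit, and repeat. The stopping rule ignores the bits, and $\gamma\tau\le\ell_1\le C\tau$. This gives (i)--(iii).

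Let $n=\lfloor m\EE\tau\rfloor$. The product of the first $m$ new steps differs from $g_1\cdots g_n$ by a word of mean length $o(m)$. Hence
\[
hn\le H(X_m\mid a_1,\dots,a_m)+m\big(H(a_1)+\log2\big)+o(m).
\]
The valuations of $a_1$ are $O(\tau)$, so $H(a_1)=O(\log\EE\tau)$ as $\kappa\to0$. Also $\EE\tau\ge1/\kappa$, and $\chi'=\chi\EE\tau$ by Wald's identity. So (iv) holds for small $\kappa$.
\end{proof}

We fix these data. Put $t_i=\ell_1+\dots+\ell_i$. We say that \emph{step} $i$ occupies the time interval $[-t_i,-t_{i-1})$. The next estimate holds for any i.i.d.\ positive integer lengths.

\begin{lem}\label{meet}
For a finite set $S\subset\ZZ$ and a function $f\ge0$,
\[
\EE\exp\Big(\sum_{i:\ \text{step $i$ meets $S$}}f(\ell_i)\Big)\le\exp\Big(|S|\,\EE\big[\ell_1(e^{f(\ell_1)}-1)\big]\Big).
\]
\end{lem}

\begin{proof}
Let $g(t)=\EE\big[e^{f(\ell_1)}-1;\ [-t-\ell_1,-t)\cap S\neq\emptyset\big]$. The exponential of the $j$-th partial sum, divided by $\prod_{i<j}(1+g(t_i))$, is a martingale. The $t_i$ are distinct, so this product is at most $\exp\sum_tg(t)$, which is bounded by the right hand side.
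\end{proof}

\section{The factor of full dimension}

\subsection{Entropy at the real place}

We run Hochman's argument conditionally on the slopes. A version for finitely many contractions is in \cite{SSS}. In this subsection, entropies are computed with the sequence $(a_i)$ fixed, so they are random variables.

\begin{prop}\label{dim}
$\EE H(X_m;|A_m|)/m\to\chi'$.
\end{prop}

\begin{proof}
Write $X=X_\infty=X_m+A_mX^{(m)}$, and let $\theta$ be the shift on sequences of slopes. By Lemma \ref{ladder}(iii), $|X|$ is bounded by a function of the slopes with integrable logarithm. Hence $H(X;1)$ is integrable, and $H(X;|A_m|)-H(X_m;|A_m|)$ is bounded in $L^1$. Put $e_k=H(X;|A_k|)-H(X;1)-C$. By (\ref{conc}),
\begin{equation}\label{super}
H(X;|A_{j+k}|)-H(X;|A_j|)\ge e_k\circ\theta^j .
\end{equation}
By Kingman's theorem, $e_k/k\to\alpha\chi'$ almost surely and in $L^1$, for some $\alpha\in[0,1]$. Suppose that $\alpha<1$.

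The function $\varphi(t)=H(X;2^{-t})-\alpha t\log2$ is $o(t)$, and $|\varphi(t)-\varphi(t')|\le|t-t'|+C$. Fix $k$ and put $T_j=-\log_2|A_{jk}|$. By (\ref{super}), the increment $\varphi(T_{j+1})-\varphi(T_j)$ is at least $(e_k+\alpha\log|A_k|)\circ\theta^{jk}$. The Ces\`aro means of the increments tend to $0$. So the Ces\`aro means of their absolute values have upper limit at most $2\EE\big|e_k+\alpha\log|A_k|\big|$, which is $o(k)$. Taking $L$ much larger than $k$, we obtain, almost surely,
\begin{equation}\label{slope}
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1{nL}\sum_{i\le n}|\varphi(i+L)-\varphi(i)|=0 .
\end{equation}

Let $U_0=X_m/A_m$. Given the slopes, its values are $e^{-Ct_m}$-separated. Take for $n$ a fixed multiple of $m$, so large that $2^{-n}<e^{-Ct_m}$ with probability tending to $1$. Let $U$ and $V$ be the fractional parts of $U_0$ and $X^{(m)}$. With error terms understood in probability,
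\begin{align*}
H(U+V;2^{-n}\mid\lfloor U_0\rfloor)&\le H(X;|A_m|2^{-n})-H(X;|A_m|)+O(1)\\
&=\alpha n\log2+o(m)=H(V;2^{-n})+o(m).
\end{align*}
For each value of $\lfloor U_0\rfloor$, the entropy on the left is at least $H(V;2^{-n})-C$. So the hypothesis of Theorem A holds for most values of $\lfloor U_0\rfloor$. Take $\varepsilon<(1-\alpha)/2$ and then $L$ large. By (\ref{slope}) for $X^{(m)}$, the set of indices in Theorem A has at most $\varepsilon n$ elements, with probability at least $1-\varepsilon$ for large $m$. Therefore $H(U;2^{-n}\mid\lfloor U_0\rfloor)=o(m)$, and by separation $H(X_m)=\alpha\chi'm+o(m)$ in probability. Since $H(X_m)\le Ct_m$, this also holds in mean, which contradicts Lemma \ref{ladder}(iv).
\end{proof}

\subsection{From entropy to Fourier coefficients}\label{strides}

Fix $m$, and group the steps into \emph{strides} of $m$ consecutive steps. Stride $j$ occupies $\Gamma_j=[-t_{jm},-t_{(j-1)m})$. Let $\pi$ be the conditional probability, given the slopes, of the value taken by $\lfloor X_m/|A_m|\rfloor$. The \emph{label} of the first stride is the pair $(\lfloor X_m\rfloor,\lfloor-\log\pi\rfloor)$. Let $\rho_1$ be the law of $X_m$ given the slopes and the label, and put
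\[
x_1=\log\ \sup_{y\in\RR}\ \sum_{z\in\ZZ,\ |z-y|\le1/|A_m|}\ \sup_{|\eta-z|\le1/2}|\hat\rho_1(\eta)|^2 .
\]
Define the label of stride $j$, and $\rho_j$ and $x_j$, by shifting. The pairs $(|\Gamma_j|,x_j)$ are i.i.d., and $0\le x_j\le C|\Gamma_j|$.

Let $\omega$ consist of all the slopes and all the labels. Let $\nu_\omega$ be the conditional law, given $\omega$, of the sum in Lemma \ref{ladder}(i). Then $\nu=\EE\nu_\omega$. Since $\cos^2(\pi x)\le e^{-\|x\|^2}$, conditional independence gives
\begin{equation}\label{factor}
|\hat\nu_\omega(\xi)|^2\le G(\xi)e^{-Q(\xi)},\qquad G(\xi)=\prod_j|\hat\rho_j(\xi A_{(j-1)m})|^2,\quad Q(\xi)=\sum_{i\ge1}\|\xi A_i\|^2 .
\end{equation}

\begin{lem}\label{sieve}
$\EE x_1=o(m)$ as $m\to\infty$.
\end{lem}

\begin{proof}
Put $a=|A_m|$, and translate $\rho_1$ so that it is supported in $[0,1]$. On a unit interval, $\sup|f|^2\le\int(2|f|^2+|f'|^2)$. Majorizing an interval of length $4/a$ by a Fej\'er kernel, we get
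\[
e^{x_1}\le Ca^{-1}(\rho_1\times\rho_1)\{|x-x'|\le a\}\le Ca^{-1}\pi/\pi',
\]
where $\pi'$ is the probability of the label given the slopes. Now $\EE\log(\pi/a)=o(m)$ by Proposition \ref{dim}. The mean of $-\log\pi'$ is the conditional entropy of the label, which is $O(\log m)$.
\end{proof}

\section{Expansions of frequencies}

\subsection{Tracks and expansions}

As in the argument of Erd\H{o}s and Kahane \cite{Er,Ka}, we follow the integers nearest to $\xi A_i$. Fix a large constant $C_0$. A \emph{track} is a sequence $(u_s)_{s\le0}$ of positive elements of $(P)$, with $u_0=1$, such that
\[
v_p(u_s)=s,\qquad|v_l(u_{s+1}/u_s)|\le C_0,\qquad u_t\le C_0e^{-(t-s)/C_0}u_s\quad(s\le t).
\]
An \emph{expansion} of $\xi\in\ZZ$ along the track is a sequence $q_s\in u_s\ZZ$ such that $q_0=\xi$, $|q_s-\xi|\le C_0u_s$, and $q_s=0$ for $-s$ large. We put $q_s=\xi$ for $s>0$, and
\[
y_s=q_{s+1}-q_s,\qquad y_{[a,b)}=q_b-q_a .
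\]
A time $s$ with $y_s\ne0$ is a \emph{jump}. For $a<b\le0$, the rational number $y_{[a,b)}/u_a$ is bounded. Its denominator divides that of $u_b/u_a$, which is prime to $p$ and at most $e^{C(b-a)}$. This gives the following two properties.
\begin{enumerate}
\item[(E1)] $v_p(y_s)\ge s$, and $y_s/u_s$ lies in a fixed finite set.
\item[(E2)] There is an integer constant $K\ge2$ such that, for any two expansions along the same track, $y_{[a,b)}-y'_{[a,b)}$ either vanishes or has $p$-adic valuation less than $a+K(b-a)$. One of the two may be the zero expansion.
\end{enumerate}

The walk defines a track as follows. For $l\in P$, let $\pi_l(t)$ be the linear interpolation of the values $\pi_l(t_i)=v_l(A_i)$, and put $u_{-t}=\prod_ll^{-\lceil\pi_l(t)\rceil}$. Then $u_{-t_i}=1/|A_i|$. Given $\xi\in\ZZ$, let $q_{-t_i}$ be the multiple of $1/|A_i|$ nearest to $\xi$, with a fixed rule for ties. We call step $i$ \emph{broken} if $q_{-t_i}\ne q_{-t_{i-1}}$. Since $|a_i|<1$, this happens exactly when $q_{-t_{i-1}}A_i\notin\ZZ$. Inside a broken step, let $q_s$ be the multiple of $u_s$ nearest to $\xi$. On the other steps, keep $q_s$ constant; then $q_s\in u_s\ZZ$ by convexity. If $C_0$ is large enough, this is an expansion along a track. We call it the \emph{walk expansion} of $\xi$. It has at most
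\[
N(\xi)=\sum_{i\text{ broken}}\ell_i
\]
jumps.

\subsection{Two frequencies cannot both have few jumps}

For integers $\xi\ne\xi'$ and a track $u$, the \emph{splitting time} is the time $s<0$ such that $s+1$ is the smallest $t$ with $u_t\le|\xi-\xi'|$. Thus $cu_s\le|\xi-\xi'|<u_s$. The next lemma uses the subspace theorem in the way Corvaja and Zannier \cite{CZ} do for lacunary series.

\begin{lem}\label{window}
There is an integer $K_1\ge2$ such that for every $r$ there is $R_0$ with the following property. Take expansions of $\xi\ne\xi'$ along tracks $u$ and $u'$, and let $s$ be the splitting time for $u$. Let $R\ge R_0$ be an integer such that $s+K_1R\le0$ and $|v_l(u_s/u'_s)|\le R$ for all $l\in P$. Then one of the two expansions has at least $r$ jumps in $[s+R,s+K_1R)$.
\end{lem}

\begin{proof}
Choose an integer constant $C_1$ so that $u_t,u'_t\le e^{-R}u_s$ for all $t\ge a:=s+C_1R$. Put $z_0=(q_a-q'_a)/u_s$. For large $R$ we have $c\le|z_0|\le C$ and $|z_0|_l\le e^{C_2R}$ for $l\in P$. Choose $K_1>C_1$ with $K_1\log p\ge|P|C_2+2$, and put $b=s+K_1R$. Then
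\[
L:=\frac{q_b-q'_b}{u_s}=z_0+e_1z_1+\dots+e_jz_j,\qquad|L|_p\le p^{-K_1R}.
\]
Here there is one term $e_iz_i$ for each jump of either expansion in $[a,b)$. The $e_i$ lie in a fixed finite set. For $i\ge1$, the $z_i$ lie in $(P)$, have valuations $O(R)$, and satisfy $|z_i|\le e^{-R}$.

If the lemma fails for some $r$, there is a sequence of vectors $(z_0,\dots,z_j)$ satisfying these estimates, with $R\to\infty$ and with fixed $j$ and fixed rational $e_i$. Take such a sequence with $j$ minimal. Apply Theorem B with the forms $L,z_1,\dots,z_j$ at $p$ and the coordinates at the other places. By the product formula, the double product is $|L|_p\prod_{v\ne p}|z_0|_v\le e^{-R}$. Also $\prod_v\max_i|z_i|_v\le e^{CR}$. So a nontrivial relation $\sum d_iz_i=0$ holds along a subsequence. Comparing real sizes gives $d_0=0$. The relation therefore eliminates one of $z_1,\dots,z_j$ from $L$, which contradicts minimality.
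\end{proof}

From now on $n$ is a large power of $2$, and
\[
\Xi_n=\{\xi\in\ZZ:|\xi|\le e^{n/C_0}/(3C_0)\}.
\]
Two elements of $\Xi_n$ split in $[-n,0)$. If $\xi\notin\Xi_{n/2}$, then $\xi$ and $0$ split before time $-cn$. Apply Lemma \ref{window} with $u'=u$, the zero expansion, and $R=R_0K_1^j$. The windows are disjoint and $r$ is arbitrary, so
\begin{equation}\label{superlog}
\min\{N(\xi):\xi\in\ZZ\setminus\Xi_{n/2}\}\big/\log n\longrightarrow\infty .
\end{equation}

\subsection{Types}

We now sort expansions into a small number of classes, within each of which splitting times lie in a small set. Fix a large integer constant $K_2$. For an interval $I$, let $\hat I$ be its $K_2|I|$-neighbourhood. A dyadic interval $I$ is a \emph{fork} of a finite set $E\subset\ZZ$ if $\hat I$ contains two points of $E$ at distance at least $|I|$. The following count is familiar from well-separated pair decompositions \cite{CK}.

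\begin{lem}\label{forks}
$E$ has at most $C|E|$ forks.
\end{lem}

\begin{proof}
Let $I$ be a fork of length $R$. The gaps $g$ between consecutive points of $E\cap\hat I$ satisfy $g\le CR$ and $\sum g/R\ge1$. For each $R$, a given gap occurs for boundedly many $I$. So the number of forks is at most $\sum_g\sum_{R\ge g/C}Cg/R\le C|E|$, where $R$ runs over the powers of $2$.
\end{proof}

Let $r$ be an integer, and let $R_0=R_0(r)\ge8$ be a power of $2$ given by Lemma \ref{window}. The \emph{markers} of an expansion of $\xi\in\Xi_n$ are every $r$-th jump, together with the powers of $2$ in $[1,K_2n]$. Its \emph{tree} $T$ is the set of dyadic intervals $I\subset[-n,0)$, with $|I|\ge R_0$, such that $I$ and all its dyadic ancestors in $[-n,0)$ are forks of the set of markers. Let $D$ be the union of the nodes of $T$ of length $R_0$. A node $I$ is \emph{dense} if $\hat I$ contains more than $\delta|I|/4$ jumps, where $\delta>0$ is a constant fixed in Section \ref{guess}.

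The \emph{type} of the expansion consists of the tree $T$, the set of dense nodes, and the integers $\lfloor v_l(u_b)/|I|\rfloor$ for all nodes $I=[a,b)$ and all $l\in P$. These integers vanish at the root. At any other node they have boundedly many possible values, given those at the parent. So, with constants independent of $r$,
\begin{equation}\label{types}
\#\{\text{types with }|T|\le j\}\le e^{Cj},
\end{equation}
and for the walk expansion of $\xi$,
\begin{equation}\label{treesize}
|T|\le C\big(N(\xi)/r+\log n\big).
\end{equation}

\begin{lem}\label{split}
If $\xi\ne\xi'$ in $\Xi_n$ have expansions of the same type, along tracks $u$ and $u'$, then their splitting time for $u$ lies in $D$. The number of integers that have an expansion of a given type, along any track, is at most $e^{C|D|}$.
\end{lem}

\begin{proof}
Let $s$ be the splitting time. We show, descending from $[-n,0)$, that each dyadic interval $I\ni s$ with $|I|\ge R_0$ is a node. Either $I=[-n,0)$, or the parent of $I$ is a node. In both cases $|v_l(u_s/u'_s)|\le C_3|I|$ for all $l$, with an integer constant $C_3$. Consider the three windows $[s+R,s+K_1R]$, where $R=(2K_1)^iC_3|I|$ and $i=0,1,2$. They are at distance at least $|I|$ from each other, and they lie in $\hat I$ if $K_2\ge4K_1^3C_3$. Each window contains a marker of one of the two expansions. This follows from Lemma \ref{window} if $s+K_1R\le0$, and otherwise the window contains a power of $2$. Two of these three markers belong to the same expansion. So $I$ belongs to the tree of that expansion, which is $T$.

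It follows that $\log|\xi-\xi'|$ lies in one of $|D|/R_0$ intervals $[\alpha_i,\alpha_i+CR_0]$ determined by the type. Hence $\xi$ is determined by the residues of the integers $\lfloor\xi e^{-\alpha_i}\rfloor$ modulo $\lceil e^{CR_0}\rceil+1$.
\end{proof}

\subsection{Damping}

Suppose that step $i$ is broken, and let $z,z'$ be the chosen nearest integers to $\xi A_{i-1},\xi A_i$. Then $e^{-C\ell_i}\le|z'-a_iz|\le\|\xi A_{i-1}\|+\|\xi A_i\|$. Let $\beta_L(\xi)$ be the number of broken steps of length at most $L$. We obtain
\begin{equation}\label{short}
Q(\xi)\ge c_L\,\beta_L(\xi).
\end{equation}
We have to exclude frequencies that break only long steps. Let $\beta(\xi)$ be the number of all broken steps.

\begin{lem}\label{passage}
For each fixed $\xi\in\ZZ$ and $x\ge0$, $\PP[N(\xi)>C\beta(\xi)+Cx]\le e^{-x}$.
\end{lem}

\begin{proof}
Let $z\ne0$ be an integer, and let $\sigma$ be the first $i$ with $zA_i\notin\ZZ$. At time $\sigma$, one of the random walks $v_l(zA_i)$ becomes negative for the first time. If $\ell_\sigma=\ell$, it does so from a point of $[0,C\ell]$. A random walk on $\ZZ$ with finite variance, unless it is constant, spends a mean time $O(\ell^2)$ in $[0,C\ell]$ before becoming negative, wherever it starts. Hence $\PP[\ell_\sigma=\ell]\le C\ell^2\,\PP[\ell_1=\ell]$, and $\EE e^{c\ell_\sigma-C}\le1$ uniformly in $z$. We apply this at time $0$ and after each broken step, until the nearest integer is $0$. This gives $\EE e^{cN(\xi)-C\beta(\xi)}\le1$.
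\end{proof}

\begin{prop}\label{damping}
Almost surely, for all large $n$ and all $\xi\in\Xi_n$,
\[
Q(\xi)\ge cN(\xi)-C\log n .
\]
\end{prop}

\begin{proof}
Until $r$ and $L$ are fixed, the constants do not depend on them. For each type, apply Lemma \ref{passage} to each of the integers counted in Lemma \ref{split}, with $x=C(|T|+|D|+\log n)$. By (\ref{types}), outside an event of probability $O(1/n)$, the walk expansion of every $\xi\in\Xi_n$ satisfies
\[
N(\xi)\le C\big(\beta(\xi)+|T|+|D|+\log n\big).
\]
Let $\hat D$ be the $K_2R_0$-neighbourhood of $D$, so that $|\hat D|\le CR_0|T|$. Let $L\ge R_0$ be so large that $R_0\,\EE[\ell_1e^{c\ell_1};\ell_1>L]\le1$. By Lemma \ref{meet} and (\ref{types}), outside another event of probability $O(1/n)$, the following holds for all types: the steps longer than $L$ that meet $\hat D$ have total length at most $C(|T|+\log n)$.

A node $I$ of length $R_0$ is a fork. So $\hat I$ meets a broken step, except for boundedly many nodes near $0$. A step of length $\ell$ accounts for such nodes of total length at most $\ell+CR_0$. Therefore
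\[
|D|\le C\big(R_0+L\beta_L(\xi)+|T|+\log n\big).
\]
Using $\beta(\xi)\le\beta_L(\xi)+N(\xi)/L$ and (\ref{treesize}), we find
\[
N(\xi)\le C\big(L\beta_L(\xi)+N(\xi)/L+N(\xi)/r+R_0+\log n\big).
\]
Choose $r$ and then $L$ large, and use (\ref{short}). The exceptional probabilities are summable, because $n$ runs over powers of $2$.
\end{proof}

\section{Entropy at the $p$-adic place}

In this section the track is fixed. We consider a random expansion along it, with an arbitrary finitely supported law and at most $N$ jumps. For an interval $F=[a,b)$, let $n_F$ be the number of jumps in $F$, and put
\[
w(F)=\EE n_F,\qquad\lambda(F)=H(y_F\mid y_F\bmod p^b).
\]
We call $\lambda(F)$ the \emph{loss} of $F$. By (E1) and the chain rule, it is subadditive on adjacent intervals.

Let $D$ be a union of $k$ disjoint intervals of length $R_0\ge8$. An interval $[b-R,b)$ is \emph{light} if it meets $D$ and, almost surely, $[b,b+KR)$ contains at most $\delta R/2$ jumps.

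\begin{prop}\label{loss}
For every $\varepsilon>0$ there are an integer $R$, with $R_0\le R\le C_{\varepsilon,R_0}$, and a partition of $\ZZ$ into intervals of length $R$, whose light members satisfy
\[
\sum_{I\text{ light}}\lambda(I)\le\varepsilon(N+|D|)+Ck .
\]
\end{prop}

This is a $p$-adic relative of the theorem of Jordan and Rapaport \cite{JR} on projections of ergodic measures. Here there is no stationarity, and the error must be small compared with the number of jumps, however far apart they are. The proof takes up the rest of the section.

\subsection{Guessing the digits}\label{guess}

We say that a number is \emph{hidden at $b$ with weight at most $j$} if it is $\equiv0\bmod p^b$ and equals $y_{[a,b)}$, for some $a\le b$ and some expansion along the track with at most $j$ jumps in $[a,b)$.

\begin{lem}\label{hidden}
At most $e^{Cj}$ numbers are hidden at $b$ with weight at most $j$.
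\end{lem}

\begin{proof}
Erase the loops of the sequence $q_a,\dots,q_b$. After decreasing $j$, this leaves jumps $s_1<\dots<s_j$ such that the sums $S_i=y_{s_1}+\dots+y_{s_i}$, $0\le i\le j$, are distinct, $S_j$ is our number, and $S_{i'}-S_i=y_{[s_{i+1},s_{i'}+1)}$ for $i<i'$. For $0\le i<j$, put
\[
d_i=\min(v_p(S_i),b)-s_{i+1}.
\]
These integers are nonnegative by (E1). The pairs $(d_i,y_{s_{i+1}}/u_{s_{i+1}})$ determine $S_1,\dots,S_j$ one after the other. Since $\sum_d(1+d)^{-2}$ converges, it is enough to prove that $\sum_i\log(1+d_i)\le Cj$.

Let $R$ be a power of $2$ with $KR\le d_i$. Let $i'>i$ satisfy $s_{i'}<s_{i+1}+R$. By (E2),
\[
v_p(S_{i'}-S_i)<s_{i+1}+KR\le\min(v_p(S_i),b).
\]
Hence $v_p(S_{i'})<s_{i+1}+KR$. It follows that $i'<j$, that $d_{i'}<KR$, and that $s_{i'+1}<s_{i+1}+KR$. For the largest such $i'$ we also have $s_{i'+1}\ge s_{i+1}+R$. So the dyadic interval of length $R$ containing $s_{i+1}$ is a fork of $\{s_1,\dots,s_j\}$, provided $K_2\ge K$. The inequality $d_{i'}<KR$ shows that different pairs $(i,R)$ give different forks. By Lemma \ref{forks} there are at most $Cj$ pairs, which is the required bound.
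\end{proof}

By (E1), we can fix $\delta>0$ so small that the following holds for every interval $B$ of any length $M$: the set $\Sigma_B$ of values of $y_B$ attained with at most $\delta M$ jumps has at most $p^{M/2}$ elements.

Let $J=[b,b')$ be cut into \emph{blocks} of length $M\ge8$. Some blocks are declared \emph{near}, and the times in the other blocks are called \emph{far}. Let $V=y_J\bmod p^{b'}$, with $p$-adic digits $V_s$, $s\in J$. We guess the digits at far times by the weighted majority rule of Littlestone and Warmuth \cite{LW}.

\begin{lem}\label{predict}
There is a constant $\Lambda$ with the following property. One can assign to every string of digits on $J$ a guess for each far digit, and numbers $1=W_b\ge W_{b+M}\ge\dots\ge W_{b'}\ge0$, so that the guess at $t$ and the number $W_t$ depend only on the digits before $t$, and:
\begin{enumerate}
\item[(a)] the number of wrong guesses is at most $4\log(1/W_{b'})$;
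\item[(b)] given the digits before a block $[t,t+M)$, at most half of the $p^M$ continuations have $W_{t+M}>e^{-M/10}W_t$;
\item[(c)] if there are $j$ near blocks, then for the digits of $V$,
\begin{multline*}
\EE\log\frac1{W_{b'}}\le\sum_{B\text{ near}}\Big(\lambda(B)+M\log p\cdot\PP[n_B>\delta M]\Big)-\lambda(J)\\
+\Lambda\sum_{B\text{ not near}}w(B)+j+1 .
\end{multline*}
\end{enumerate}
Moreover, every interval $F$ satisfies
\begin{equation}\label{crude}
\lambda(F)\le\Lambda w(F)+1 .
\end{equation}
\end{lem}

\begin{proof}
Consider the nonzero numbers $z\equiv0\bmod p^s$ that have the form $y_{[a,s)}$ or $y_{[a,s+1)}$. Put $\kappa_s(z)=e^{-\Lambda i}$, where $i$ is the least number of jumps needed to write $z$ in this way. Put $\kappa_s=0$ elsewhere. By Lemma \ref{hidden} and (E1), $\sum_z\kappa_s(z)\le1/2$ for a large constant $\Lambda$. For a near block $B=[t,t+M)$, let $\kappa_B(z)$ be $\PP[y_B=z\mid y_B\equiv z\bmod p^{t+M}]$, multiplied by $p^{-M/2}$ when $z\notin\Sigma_B$. It is zero if the conditioning event is null.

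We keep a list of weighted \emph{candidates} $x\in\QQ$. At time $t$, every candidate is $\equiv V\bmod p^t$, and $W_t$ is the total weight. We start with the candidate $0$, of weight $1$, and update as follows.
\begin{itemize}
\item Across a near block $B=[t,t+M)$, replace $x$ by all the $x+z\equiv V\bmod p^{t+M}$, multiplying the weight by $\kappa_B(z)$.
\item At a far time $s$, guess the digit that has the largest total weight among the candidates. Keep $x$ unchanged if $x\equiv V\bmod p^{s+1}$. Otherwise replace it by all the $x+z\equiv V\bmod p^{s+1}$, multiplying the weight by $\kappa_s(z)$.
\item At the end $t$ of a maximal interval of far times, replace $x$ by $x$ itself, with factor $1/2$, and by all the $x+z$, with factors $\kappa_t(z)$.
\end{itemize}
No update increases the total weight. A wrong guess multiplies it by at most $3/4$, which gives (a). In a block that is not near, at least half of the continuations produce $M/2$ or more wrong guesses. In a near block, the mean of $W_{t+M}$ over all continuations is at most $(|\Sigma_B|p^{-M}+p^{-M/2})W_t\le2p^{-M/2}W_t$. This gives (b).

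We follow one line of candidates. Across a near block, add $y_B$. At a far time $s$, move to $y_{[b,s+1)}$ whenever the current candidate must be replaced. At the end $t$ of a far interval, move to $y_{[b,t)}$. These moves are allowed, and there are at most $j+1$ far intervals. So the final weight of $y_J$ is at least
\[
2^{-j-1}\prod_{B\text{ near}}\kappa_B(y_B)\prod_{B\text{ not near}}e^{-\Lambda n_B}.
\]
Applying (\ref{gibbs}) to the law of $y_J$ given $V$ proves (c). When all times are far, the blocks play no role, and $W_{b'}\le1$ gives (\ref{crude}).
\end{proof}

\subsection{Sparse jumps cannot absorb a loss}

For $F=[a,b)$, put
\[
\Phi(F)=2H\big((y_s)_{s\in F}\big)-H(y_F\bmod p^b),
\]
so that $0\le\Phi(F)\le2\sum_{s\in F}H(y_s)$. For adjacent intervals $I=[a,b)$ and $J=[b,b')$, put $d(I,J)=\Phi(I)+\Phi(J)-\Phi(I\cup J)$. Write
\[
U=y_I,\quad\bar U=U\bmod p^b,\quad V=y_J\bmod p^{b'},\quad S=U+V\bmod p^{b'}.
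\]
Since $S$ determines $\bar U$, we have $\MI(U;S\mid\bar U)=H(S)-H(\bar U)-H(V)+\MI(U;V)$. Hence
\begin{equation}\label{defect}
d(I,J)\ge\MI(U;V)+\MI(U;S\mid\bar U)\ge0 .
\end{equation}
This uses only the inequality $v_p(y_s)\ge s$.

\begin{lem}\label{absorb}
Let $R$ be a multiple of $M$, and let $I=[b-R,b)$ and $J=[b,b')$ with $b'=b+KR$. In the notation of Lemma \ref{predict},
\[
\lambda(I)\le C\,\EE\log(1/W_{b'})+j+C_M\,d(I,J).
\]
\end{lem}

\begin{proof}
Write $d=d(I,J)$. As in Tao's entropy form of the Balog--Szemer\'edi--Gowers theorem \cite{Ta}, let $(U',V')$ be a copy of $(U,V)$ with the same $S$, conditionally independent of $(U,V)$ given $S$. Put $\Delta=U-U'\bmod p^{b'}$, so that $V'=V+\Delta$. Since $U$ determines $U'\bmod p^b$,
\[
\MI(\Delta;V)\le\MI(U;V)+H(U'\mid U)-H(U'\mid S)\le\MI(U;V)+\MI(U;S\mid\bar U)\le d .
\]
By symmetry, $\MI(\Delta;V')\le d$.

For $F=[t,t')\subset J$, let $V_F,V'_F,\Delta_F\in\ZZ/p^{|F|}\ZZ$ be the numbers formed by the digits in $F$. Let $\mathcal G_F$ be generated by the digits of $V$ and $V'$ before $t$. Then $V'_F-V_F-\Delta_F$ is $\mathcal G_F$-measurable. Put
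\[
\tau(F)=\MI(\Delta_F;V_F\mid\mathcal G_F)+\MI(\Delta_F;V'_F\mid\mathcal G_F).
\]
By the chain rule, $\sum\tau(F)\le2d$ for any family of disjoint intervals $F$.

By (E2), $U'$ is determined by its residue modulo $p^{b'-M}$. Therefore
\[
H(\Delta\bmod p^{b'-M})\ge H(U'\mid U,S)=H(U\mid S)\ge\lambda(I)-d .
\]
Partition $[b,b'-M)$ into near blocks and single far times. Using $\MI(\Delta;V)\le d$ again, we get
\begin{equation}\label{sumF}
\lambda(I)\le2d+\sum_FH(\Delta_F\mid\mathcal G_F).
\end{equation}
We bound each term on an atom of $\mathcal G_F$, with all quantities conditioned on that atom.

\emph{Far times.} Let $F=\{s\}$. Let $\theta$ be the sum of the probabilities that $V_s$ and $V'_s$ are wrongly guessed. We claim that
\[
H(\Delta_s)\le C(\theta+\tau(F)).
\]
We may assume that $0<\theta<1$. If both guesses are right, $\Delta_s$ takes a known value. Let $z\le\theta$ be the probability that it takes another value. Then $H(\Delta_s)\le z\log(1/z)+Cz\le z\log(1/\theta)+C\theta$. Let $E$ be the event that $\Delta_s$ takes another value and $V_s$ is wrongly guessed. After exchanging the roles of $V_s$ and $V'_s$ if necessary, $\PP[E]\ge z/2$. If $\Delta_s$ and $V_s$ were independent, $E$ would have probability at most $z\theta$. The variational formula for relative entropy, with test function $1_E\log(1/\theta)$, gives $\tau(F)\ge\frac z2\log(1/\theta)-z$. This proves the claim.

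\emph{Near blocks.} Let $F=[t,t+M)$ and $F^+=[t,t+2M)$. We claim that
\[
H(\Delta_F)\le1+C_M\tau(F^+)+C\,\EE\log(W_{t+M}/W_{t+2M}).
\]
Consider random elements $X,Z$ of $\ZZ/p^{2M}\ZZ$. If $Z$ is independent of $X$ and also of $X+Z$, then the law of $X$ is invariant under the differences of values of $Z$. If moreover $Z\bmod p^M$ is not constant, this law is invariant under the subgroup generated by $p^M$. By compactness, there is therefore $c_M>0$ with the following property. If $H(\Delta_F)\ge1$ and $\tau(F^+)\le c_M$, then the law of $V_{F^+}$ is within $1/4$, in total variation, of a law whose last $M$ digits are uniform given the first $M$. In that case (b) gives $\EE\log(W_{t+M}/W_{t+2M})\ge M/40$. Since $H(\Delta_F)\le M\log p$, the claim holds in every case.

We insert the two claims in (\ref{sumF}). The wrong guesses are bounded by (a), applied to $V$ and to $V'$, which have the same law. The intervals $F^+$ form two disjoint families, so the terms $\tau$ add up to at most $6d$.
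\end{proof}

\subsection{Choice of scales}

For a function $f$ of intervals, write
\[
\av f_R=\frac1R\sum_{x\in\ZZ}f\big([x,x+R)\big).
\]
Put $I_b=[b-R,b)$ and $J_b=[b,b+KR)$.

\begin{lem}\label{scale}
For every $M\ge1$ and $\eta>0$, there is a multiple $R\le C_{M,\eta}$ of $M$ such that
\[
\frac1R\sum_{b:\ I_b\text{ meets }D}d(I_b,J_b)\le\eta(N+|D|).
\]
\end{lem}

\begin{proof}
For $i\ge1$, let $R_i=(K+1)^iM$, and let $D_i$ be the $R_i$-neighbourhood of $D$. Thus $|D_i|\le3R_i|D|$. Let $L$ be a large integer. For one of $j=M,LM,\dots,L^{L-1}M$, the mean number of jumps in $D_{Lj}\setminus D_j$ is at most $N/L$. By (E1), for every $x\ge1$,
\[
H(y_s)\le(\log x+C)\,\PP[y_s\ne0]+1/x .
\]
Take $x=R_j$ on $D_j$, and $x=R_{Lj}$ on $D_{Lj}\setminus D_j$. This gives $\sum_{s\in D_{Lj}}H(y_s)\le Cj(N+|D|)$.

Replace $y_s$ by $0$ outside $D_{Lj}$. For $R=R_i$ with $i<Lj$, this does not change the sum in the lemma, and (\ref{defect}) remains valid. Now $0\le\av\Phi_R\le Cj(N+|D|)$ for all $R$. So one of these $R_i$, say $R$, satisfies $\av\Phi_R-\av\Phi_{(K+1)R}\le C(N+|D|)/L$. Since $\Phi$ is subadditive,
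\[
\frac1R\sum_{b\in\ZZ}d(I_b,J_b)=\av\Phi_R+K\av\Phi_{KR}-(K+1)\av\Phi_{(K+1)R}\le C(N+|D|)/L .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{loss}]
For $F=[x,x+L)$, put $\iota(F)=1$ if $[x-L,x+L)$ meets $D$, and $\iota(F)=0$ otherwise. Define
\[
\Psi(F)=\iota(F)\big(\lambda(F)-\Lambda w(F)\big)+\frac{4\log p}{\delta^2}\cdot\frac{\EE n_F^2}{|F|}.
\]
For $L\ge R_0$ we have $\av\iota_L\le3k$ and, by (\ref{crude}), $|\av\Psi_L|\le C(N+k)$.

Let $M\ge R_0$, and let $R$ be a multiple of $M$. Cut $J=J_b$ into blocks $B$ of length $M$, and declare $B$ near if $\iota(B)=1$. Put
\[
\Theta(J)=\sum_B\Psi(B)-\Psi(J)+\sum_B\iota(B)+\iota(J).
\]
The quadratic terms contribute
\[
\frac{4\log p}{\delta^2}\,M\sum_B\EE\Big(\frac{n_B}M-\frac{n_J}{|J|}\Big)^2 .
\]
If $\iota(J)=0$, there are no other terms. If $\iota(J)=1$, the other terms have a nonnegative sum, by the subadditivity of $\lambda$ and by (\ref{crude}) on the maximal far intervals. Hence $\Theta(J)\ge0$.

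Suppose that $I_b$ is light. Then $\iota(J)=1$ and $n_J/|J|\le\delta/2$. So the quadratic contribution is at least $M\log p\sum_B\PP[n_B>\delta M]$, and Lemma \ref{predict}(c) gives $\EE\log(1/W_{b'})\le\Theta(J)$. We apply Lemma \ref{absorb}, and then sum over $b$ using $\Theta\ge0$:
\[
\frac1R\sum_{I_b\text{ light}}\lambda(I_b)\le C\big(\av\Psi_M-\av\Psi_{KR}\big)+Ck+\frac{C_M}R\sum_{I_b\text{ meets }D}d(I_b,J_b).
\]
Let $R(M)$ be given by Lemma \ref{scale} with $\eta=\varepsilon/C_M$. Put $M_0=R_0$ and $M_{i+1}=KR(M_i)$. The differences $\av\Psi_{M_i}-\av\Psi_{M_{i+1}}$ telescope, so one with $i\le1/\varepsilon$ is at most $C\varepsilon(N+k)$. For $M=M_i$ and $R=R(M_i)$, the right hand side above is at most $C\varepsilon(N+|D|)+Ck$. The left hand side is an average over the $R$ partitions of $\ZZ$ into intervals of length $R$. It remains to rescale $\varepsilon$.
\end{proof}

\section{Absolute continuity}

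\subsection{Counting frequencies}

Recall that the function $G$ in (\ref{factor}) depends on the number $m$ of steps in a stride.

\begin{prop}\label{count}
For every $\varepsilon>0$ there is $m$ such that, almost surely, for all large $n$ and all $N\ge0$,
\[
\sum_{\xi\in\Xi_n,\ N(\xi)\le N}G(\xi)\le n^{C_\varepsilon}e^{\varepsilon N}.
\]
\end{prop}

\begin{proof}
We may assume that $\varepsilon<1$. By Lemma \ref{sieve}, we can choose $m$ with $\EE x_1<\varepsilon\EE|\Gamma_1|$.

\emph{An estimate on the environment.} Let $S$ be a fixed union of at most $k$ intervals. Let $Y$ be the sum of $x_j-\varepsilon|\Gamma_j|$ over the strides whose largest point is in $S$. Let $Y'$ be the total length of the strides that contain an endpoint of one of the intervals. Then
\[
\sum_{\Gamma_j\text{ meets }S}x_j\le\varepsilon|S|+Y+CY'.
\]
The largest point of $\Gamma_j$ is determined by the earlier strides. So $\EE e^{c_{m,\varepsilon}Y}\le1$, by a supermartingale argument. Lemma \ref{meet} gives $\EE e^{c_mY'}\le e^{C_mk}$. By (\ref{types}) and the Borel--Cantelli lemma, the following holds almost surely for large $n$. For every type, and every set $S$ that is the union of its dense nodes of one given length,
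\begin{equation}\label{env}
\sum_{\Gamma_j\text{ meets }S}x_j\le\varepsilon|S|+C^*(|T|+\log n).
\end{equation}
Here $C^*\ge1$ depends on $m$ and $\varepsilon$, but not on $r$. We now fix $r\ge C^*/\varepsilon$, and an environment $\omega$ for which (\ref{env}) holds.

\emph{Reduction to entropy.} Let $\mathcal F$ be the set of $\xi\in\Xi_n$ with $N(\xi)\le N$ and $G(\xi)>0$ whose walk expansion has a given type. Assume that it is not empty. Let $\xi$ be random in $\mathcal F$, with law proportional to $G$. Then
\begin{equation}\label{logsum}
\log\sum_{\mathcal F}G=H(\xi)+\EE\log G(\xi).
\end{equation}
For $F=[a,b)$ with $b\le0$, put $\eta(F)=H(q_b\mid q_a)$. This is subadditive on adjacent intervals. When $a\le b$, the value of $q_b$ leaves boundedly many choices for $q_a$. Hence $\eta(F')\le\eta(F)+C$ for $F'\subset F$. Also $H(q_{-n})\le C$. It follows that, for any finite cover of $[-n,0)$ by such intervals,
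\begin{equation}\label{cover}
H(\xi)\le\sum_F(\eta(F)+C).
\end{equation}
We have three bounds for $\eta$.
\begin{enumerate}
\item[(1)] $\eta(F)\le\lambda(F)$, because $y_{[a,b)}\equiv-q_a\bmod p^b$.
\item[(2)] $\eta(\Gamma_j)+\EE\log|\hat\rho_j(\xi A_{(j-1)m})|^2\le x_j$. Indeed, write $\Gamma_j=[a,b)$ and $A=A_{(j-1)m}$. The integer $q_bA$ is within $1/2$ of $\xi A$, and within $|A/A_{jm}|$ of $q_aA$. So the bound follows from (\ref{gibbs}), applied conditionally on $q_a$.
\item[(3)] $\eta(F)\le C$ if $F=[a,b)$ does not meet $D$. Indeed, $q_a$ confines $\xi$ to an interval of length $Cu_a$. By Lemma \ref{split}, two elements of $\mathcal F$ are at distance either at least $u_a/C_0$ or less than $u_b$. This leaves boundedly many choices for $q_b$.
\end{enumerate}

\emph{The cover.} The set $D$ is a union of $k\le|T|$ intervals of length $R_0$. Apply Proposition \ref{loss} to the walk expansion of $\xi$, with $\varepsilon/R_0$ in place of $\varepsilon$. We get $R\le C_\varepsilon$ and a partition whose light members, at most $2k$ in number, have total loss at most $\varepsilon N+C|T|$. Let $R'$ be the power of $2$ in $[R,2R)$, and let $S$ be the union of the dense nodes of length $R'$. By the definition of dense nodes, $|S|\le CN$.

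Every point of $D\setminus S$ lies in a light member of the partition. Indeed, it lies in a node $I'$ of length $R'$ that is not dense. If $I_b$ contains the point, then $J_b\subset\hat I'$, provided $K_2\ge K+1$. So $J_b$ contains at most $\delta R'/4<\delta R/2$ jumps.

We cover $[-n,0)$ by the light intervals, by the components of the union of the strides that meet $S$, and by the remaining gaps, which do not meet $D$. There are at most $C(|T|+1)$ intervals in this cover. At most one light interval extends beyond $0$; we cut it at $0$ and bound its contribution by $CR$. We now use (1), (2) and (3) in (\ref{cover}), and recall that every factor of $G$ is at most $1$. By (\ref{env}), (\ref{logsum}) and (\ref{treesize}),
\[
\log\sum_{\mathcal F}G\le C\varepsilon N+CC^*(|T|+\log n)+C_\varepsilon\le C\varepsilon N+C_\varepsilon\log n .
\]
By (\ref{types}) and (\ref{treesize}), at most $n^Ce^{C\varepsilon N}$ types occur. We sum over them and rescale $\varepsilon$.
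\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $c$ be the constant of Proposition \ref{damping}, which does not involve strides. Choose $m$ by Proposition \ref{count}, with $\varepsilon=c/2$. Let $N_n$ be the minimum of $N(\xi)$ outside $\Xi_{n/2}$. By (\ref{factor}) and the two propositions, almost surely, for all large $n$,
\[
\sum_{\xi\in\Xi_n\setminus\Xi_{n/2}}|\hat\nu_\omega(\xi)|^2\le n^C\sum_{N\ge N_n}e^{-cN/2}.
\]
By (\ref{superlog}), this is at most $1/n$ for large $n$. Summing over the powers of $2$ shows that $\sum_{\xi\in\ZZ}|\hat\nu_\omega(\xi)|^2$ is almost surely finite. So the image of $\nu_\omega$ in $\RR/\ZZ$ has a square integrable density, and $\nu_\omega$ vanishes on Lebesgue null sets. The same then holds for $\nu=\EE\nu_\omega$. \qed

\end{document}
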